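\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathtools,enumerate,geometry}
\usepackage[mathscr]{eucal}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ab}{\mathbf A}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\hex}{h_{\mathrm{ex}}}
\newcommand{\Ob}{\Omega_{\mathrm{bulk}}}
\newcommand{\lge}{|\log\eps|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Bulk Vortices up to the Second Critical Field]{Bulk Vortices in Superconductors up to the Second Critical Field}
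\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the zeros of Ginzburg-Landau minimizers in an applied field $\hex=b\eps^{-2}$, where $1/\eps$ is the Ginzburg-Landau parameter. For every $b\in(0,1)$, that is, all the way to the second critical field, we prove that the bulk zeros are isolated and that, weighted by their degrees, they are uniformly distributed down to the intervortex scale. The rate of convergence is $\hex^{-1/2}$, and it is optimal. If $b$ is below a fixed threshold, with no lower bound on the field, every zero is simple, has degree $+1$ and has a core of size $\eps$, and the zeros are well separated. This improves a theorem of Correggi and Kachmar, which requires $b$ to be small and has an error term that does not vanish with $\eps$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Vortices and critical fields}

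A type-II superconductor in an increasing magnetic field goes through three transitions. At $H_{c1}$ the field starts to cross the sample along vortices, at $H_{c2}$ superconductivity retreats to the boundary, and at $H_{c3}$ it disappears (see \cite{FH1,SS3}). In Ginzburg-Landau (GL) theory a vortex is a zero of the order parameter around which the phase winds. Since the work of Abrikosov \cite{Ab}, vortices are expected to fill the sample well above $H_{c1}$ and up to $H_{c2}$, with one vortex per quantum of flux.

Vortices are usually detected through their energy. This works when their cores are much smaller than their mutual distances. For fields comparable to $H_{c2}$ the two lengths have the same order, and the energy no longer counts vortices. In this paper we study the zeros directly.

\subsection{The Ginzburg-Landau functional}

Let $\Omega\subset\R^2$ be smooth, bounded and simply connected. For $\eps>0$ and $\hex=b\eps^{-2}$, we consider on $H^1(\Omega;\C)\times H^1(\Omega;\R^2)$ the functional
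\begin{equation}\label{eq:GL}
\mathcal E_{b,\eps}(\Psi,\Ab)=\int_\Omega\Bigl(|(\nabla-i\hex\Ab)\Psi|^2+\frac1{2\eps^2}(1-|\Psi|^2)^2+\hex^2|\curl\Ab-1|^2\Bigr)dx .
\end{equation}
We denote by $(\Psi_*,\Ab_*)$ any minimizer. In a suitable gauge it is smooth up to the boundary, and $|\Psi_*|\le1$. In these units $H_{c1}$ has order $\lge$ and $H_{c2}$ corresponds to $b=1$. We allow $b\in(0,1)$ to depend on $\eps$.

Close to $H_{c1}$, vortices are known to have degree one \cite{Se,SS3}. For $\lge\ll\hex\ll\eps^{-2}$, Sandier and Serfaty proved that the vorticity is uniformly distributed \cite{SS1}. They later obtained a rate and showed that the blown-up configurations minimize, on average, a Coulomb renormalized energy \cite{SS4}. Such averaged statements leave room for exceptional vortices. For fixed $b\in(0,1)$, the distributions of the energy and of $|\Psi_*|^2$ were found in \cite{SS2,HK}. As $b\to1$, the problem is related to the lowest Landau level in \cite{Al,AS,FH2}.

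The closest earlier result is due to Correggi and Kachmar \cite{CK}. For fixed small $b$, they construct disjoint balls $B(a_i,\varrho_i)$ with positive degrees $d_i$ and radii $\varrho_i\le b^{-1/2}|\log b|^{-2}\eps$, on whose boundaries $|\Psi_*|\ge\frac12$, such that
\begin{equation}\label{eq:CK}
\Bigl\|\frac{2\pi}{\hex}\sum_i d_i\delta_{a_i}-\mathscr L\Bigr\|_*\le \mathrm r(b)+o_\eps(1).
\end{equation}
Here $\mathscr L$ is the Lebesgue measure on $\Omega$, and $\|\mu\|_*$ is the supremum of $\int\varphi\,d\mu$ over the $1$-Lipschitz functions $\varphi$ with compact support in $\Omega$. The error $\mathrm r(b)$ tends to $0$ with $b$, but is at least of order $|\log b|^{-1/2}$. Their balls need not cover all the zeros. They expect each vortex to have degree one, and the area of the balls to vanish as $b\to0$.

\subsection{Vortex structure}

We write $d(a)$ for the degree of $\Psi_*$ around an isolated zero $a$.

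\begin{definition}[Vortex balls]
A disc $B(a,\varrho)$ with closure in $\Omega$ is a vortex ball of level $m>0$ if $|\Psi_*|\ge m$ on $\partial B(a,\varrho)$. Its degree is the winding number of $\Psi_*$ along $\partial B(a,\varrho)$.
\end{definition}

Given $\beta\in(0,1)$, we consider the fields
\begin{equation}\label{eq:range}
\lge^2\le\hex\le\beta\eps^{-2},
\end{equation}
and we set $\Ob=\{x\in\Omega:\dist(x,\partial\Omega)>10\sqrt{\lge/\hex}\}$.

\begin{theorem}[Vortex balls]\label{thm:balls}
There are $c,C>0$ and $0<b_0<b_1<1$, depending only on $\Omega$, with the following property. For every $\beta\in(0,1)$ there is $\eps_0>0$ such that, if $\eps<\eps_0$ and \eqref{eq:range} holds, every minimizer has a finite family of disjoint vortex balls $B(a_i,\varrho_i)$ of level $c\sqrt{1-b}$, with degrees $d_i$, such that:
\begin{enumerate}[\rm i)]
\item $\varrho_i\le C\eps$ and $1\le d_i\le C$;
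\item $\displaystyle \frac c{\sqrt{\hex}}\le\Bigl\|\frac{2\pi}{\hex}\sum_i d_i\delta_{a_i}-\mathscr L\Bigr\|_*\le\frac C{\sqrt{\hex}}$;
\item if $b\le b_0$, the balls have level $\frac12$ and degree $1$, and they cover all the zeros of $\Psi_*$; if $b\ge b_1$, they cover all the zeros in $\Ob$.
\end{enumerate}
\end{theorem}

The same distribution law holds for the zeros themselves, and it holds locally.

\begin{theorem}[Distribution of the zeros]\label{thm:zeros}
Under the assumptions of Theorem \ref{thm:balls}, the set $Z_*$ of zeros of $\Psi_*$ in $\Ob$ is finite. Moreover, with $c,C$ depending only on $\Omega$:
\begin{enumerate}[\rm i)]
\item $\sum_{a\in Z_*\cap B}(1+|d(a)|)\le C$ for every disc $B$ of radius $\hex^{-1/2}$;
\item $\displaystyle \frac c{\sqrt{\hex}}\le\Bigl\|\frac{2\pi}{\hex}\sum_{a\in Z_*}d(a)\delta_a-\mathscr L\Bigr\|_*\le\frac C{\sqrt{\hex}}$;
\item for every convex set $Q\subset\Ob$ of diameter $r$,
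\[\Bigl|\sum_{a\in Z_*\cap Q}d(a)-\frac{\hex|Q|}{2\pi}\Bigr|\le C\bigl(1+r\sqrt{\hex}\bigr).\]
\end{enumerate}
\end{theorem}

For small $b$ we describe every vortex, up to the boundary and for all applied fields.

\begin{theorem}[Vortices have degree one]\label{thm:one}
There are $b_0,\eps_0,c,T>0$, depending only on $\Omega$, such that every minimizer with $\eps<\eps_0$ and $0<\hex\le b_0\eps^{-2}$ satisfies:
\begin{enumerate}[\rm i)]
\item $\det\nabla\Psi_*(a)>0$ at every zero $a\in\overline\Omega$, so that $d(a)=+1$;
\item the zeros are at distance at least $c(\hex+\lge)^{-1/2}$ from each other and from $\partial\Omega$;
\item the discs of radius $T\eps$ centered at the zeros are disjoint, and $|\Psi_*|\ge\frac12$ outside them.
\end{enumerate}
\end{theorem}

\begin{remark}[Optimality]
For any fixed $b\in(0,1)$, the error in \eqref{eq:CK} is replaced by its exact order $\eps/\sqrt b$. Since $|\nabla|\Psi_*||\le C/\eps$, a ball of level $\frac12$ around a zero has radius at least $c\eps$, so the radii in Theorem \ref{thm:one} have the optimal order. Under \eqref{eq:range}, these balls have total area $O(b)$. The level $\frac12$ cannot be kept for $b$ close to $1$, because $|\Psi_*|\le C\sqrt{1-b}$ in the bulk (see \cite{FH2} and Lemma \ref{lem:approx}). Finally, Theorem \ref{thm:zeros} iii) shows that every disc of radius $C\hex^{-1/2}$ in $\Ob$ contains a zero of positive degree.
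\end{remark}

\begin{remark}[What is not proved]
For $b>b_0$ we do not show that each individual zero has degree $+1$. For $b_0<b<b_1$ the positive balls of Theorem \ref{thm:balls} may omit some bulk zeros, whereas Theorem \ref{thm:zeros} counts all of them. We also do not show that the zeros form a triangular lattice. Optimality of that lattice has recently been announced for the Coulomb energy \cite{O,MS} and for the lowest Landau level \cite{DS,Ch}. These are the limit models for $b\to0$ and $b\to1$, and we do not use those results.
\end{remark}

\subsection{Strategy}

In Section \ref{sec:field} we multiply the minimizer by a vortex-antivortex pair and use the decoupling identity of Lassoued and Mironescu \cite{LM}. This bounds the oscillation of the induced field by a logarithm, with a coefficient that a single vortex already saturates. In Section \ref{sec:small} we deduce that there is no room for a second vortex nearby, nor for a negative one. This is a GL counterpart of Lieb's separation argument for Coulomb charges (see \cite{RS}).

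In Section \ref{sec:large} we treat $b\ge b_0$ by showing that stable entire solutions have isolated zeros. We combine an idea of Elliott, Matano and Tang \cite{EMT}, who rotate the phase on one side of a nodal line in a bounded domain, with the logarithmic cutoff familiar from \cite{BCN}. Analyticity then gives uniform bounds. Theorems \ref{thm:balls} and \ref{thm:zeros} are proved in Section \ref{sec:proofs}.

Throughout, $\eps$ is small, and $c,C$ depend only on $\Omega$ and on the parameters shown as subscripts. The only quantity that depends on $\beta$ is the threshold $\eps_0$.

\section{The induced magnetic field}\label{sec:field}

\subsection{Scaling}

Set $D=\eps^{-1}\Omega$, $u(x)=\Psi_*(\eps x)$, $A(x)=b\eps^{-1}\Ab_*(\eps x)$, $\nabla_A=\nabla-iA$, and
\[\rho=|u|,\qquad j=\Imag(\bar u\nabla_Au),\qquad h=\curl A,\qquad H=\eps^{-2}(h-b).\]
For this $A$, the function $u$ minimizes $E(w)=\int_D|\nabla_Aw|^2+\frac12(1-|w|^2)^2$ on $H^1(D;\C)$. With $\nabla^\perp=(-\partial_2,\partial_1)$ and $n$ the normal to $\partial D$, the GL equations are
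\begin{equation}\label{eq:EL}
-\nabla_A^2u=(1-\rho^2)u,\quad -\nabla^\perp H=j\quad\text{in }D,\qquad n\cdot\nabla_Au=0,\quad H=0\quad\text{on }\partial D.
\end{equation}
We extend $H$ by zero to $\R^2$. Let $Z$ be the zero set of $u$ in $\overline D$. Off $Z$, write locally $u=\rho e^{i\vartheta}$ and set $v=j/\rho^2=\nabla\vartheta-A$. Then
\begin{equation}\label{eq:polar}
\Div(\rho^{-2}\nabla H)=h,\qquad-\Delta\rho+\rho|v|^2=\rho(1-\rho^2),\qquad \partial_n\rho|_{\partial D}=0 .
\end{equation}
In any open subset of $D$ where $Z$ is locally finite and $v\in L^1_{\rm loc}$, we have
\begin{equation}\label{eq:curl}
\curl v=\nu-h,\qquad \nu:=2\pi\sum_{a\in Z}d(a)\delta_a ,
\end{equation}
against compactly supported Lipschitz functions. To see this, apply Stokes' formula outside discs $B(a,r_k)$, with $r_k\to0$ chosen so that $r_k\int_{\partial B(a,r_k)}|v|\to0$.

\subsection{Preliminary estimates}

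\begin{lemma}\label{lem:grad}
For $0<b<1$ we have $|\nabla_Au|\le C$ in $D$. In particular, $H$ is $C$-Lipschitz on $\R^2$.
\end{lemma}

\begin{proof}
Since $\|\nabla H\|_2^2\le E(u)\le E(0)=|D|/2$, the Sobolev inequality gives $\|H\|_4\le C|D|^{1/4}\|\nabla H\|_2\le C\eps^{-3/2}$. Thus $\|h-b\|_{L^4(D)}\le C\eps^{1/2}$.

Fix $R\ge2$. Given $x\in\overline D$, choose a simply connected domain $G$ with $D\cap B(x,R)\subset G\subset D\cap B(x,2R)$, whose boundary is smooth uniformly in $x$ and in small $\eps$. In $G$ use the gauge $A=\nabla^\perp\xi$, where $\Delta\xi=h$ and $\xi|_{\partial G}=0$. Then
\begin{equation}\label{eq:gauge}
\|A\|_{L^\infty(G)}\le C_R(b+\eps^{1/2}),\qquad \Delta u=2iA\cdot\nabla u+|A|^2u-(1-|u|^2)u,
\end{equation}
and $\partial_nu=0$ on $\partial D\cap B(x,R)$. As $|u|\le1$, the $W^{2,p}$ estimates bound $u$ in $C^{1,1/2}(\overline D\cap B(x,R/2))$.
\end{proof}

The coefficients of the logarithms in the next statement are essential.

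\begin{proposition}\label{prop:log}
For $0<b<1$ and all $x,y\in\R^2$,
\begin{gather}
|H(x)-H(y)|\le\log(1+|x-y|)+C,\label{eq:dipole}\\
|H(x)|\le\tfrac12\log\bigl(1+\dist(x,\partial D)\bigr)+C\le\tfrac12\lge+C.\label{eq:mono}
\end{gather}
\end{proposition}

\begin{proof}
Let $w:\overline D\to\C$ be Lipschitz. Expand $E(uw)$ and use $\frac12\Delta\rho^2=|\nabla_Au|^2-\rho^2(1-\rho^2)$, together with the Neumann condition. This gives
\[0\le E(uw)-E(u)=\int_D\Bigl(\rho^2|\nabla w|^2+\tfrac12\rho^4(1-|w|^2)^2+2j\cdot\Imag(\bar w\nabla w)\Bigr).\]
By \eqref{eq:EL}, the last term integrates to $4\int_DH\det\nabla w$. We may replace $w$ by $\bar w$, and $\rho\le1$. Hence
\begin{equation}\label{eq:test}
4\Bigl|\int_DH\det\nabla w\Bigr|\le\int_D\Bigl(|\nabla w|^2+\tfrac12(1-|w|^2)^2\Bigr).
\end{equation}

Let $w_0(z)=z/\max\{1,|z|\}$. For $|x-y|\ge3$, take $w=w_0(\cdot-x)\overline{w_0(\cdot-y)}$. Outside $B(x,1)\cup B(y,1)$ we have $|w|=1$ and $|\nabla w(z)|=|x-y|/(|z-x||z-y|)$. So the right side of \eqref{eq:test} is at most $4\pi\log|x-y|+C$. The Jacobian of $w$ is bounded and supported in the two discs, where it has integrals $\pi$ and $-\pi$. By Lemma \ref{lem:grad}, the left side is $4\pi|H(x)-H(y)|+O(1)$. This proves \eqref{eq:dipole}.

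Now let $x\in D$ with $t=\dist(x,\partial D)\ge2$. Let $\Phi$ map $D$ conformally onto the unit disc, with $\Phi(x)=0$, and take $w=w_0(t\Phi)$. By conformal invariance, $\int_D|\nabla w|^2=2\pi\log t+2\pi$. Koebe's quarter theorem gives $|(\Phi^{-1})'(0)|\le4t$, and the growth theorem then gives $\{|\Phi|\le1/t\}\subset\overline{B(x,16)}$. Thus $1-|w|^2$ and $\det\nabla w\ge0$ are supported in this disc, and $\int\det\nabla w=\pi$. Now \eqref{eq:test} gives $4\pi|H(x)|\le2\pi\log t+C$.

The cases $|x-y|<3$ and $t<2$ follow from Lemma \ref{lem:grad}.
\end{proof}

\subsection{The local estimate}

Set
\[\ell=(b+\eps^2\lge)^{-1/2},\qquad\lambda=\sqrt{\lge/b},\qquad D_k=\{x\in D:\dist(x,\partial D)>k\lambda\},\]
so that $\Ob=\eps D_{10}$. By \eqref{eq:mono},
\begin{equation}\label{eq:h}
|h-b|\le\eps^2\lge,\qquad |h|\le\ell^{-2}.
\end{equation}
Under \eqref{eq:range}, as $\eps\to0$ we have $\ell\sqrt b\to1$, $\lambda/\ell\to\infty$, and $h/b\to1$ uniformly. The next two sections prove the following.

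\begin{proposition}\label{prop:local}
Under the assumptions of Theorem \ref{thm:balls}, for every $x\in D_7$ the set $Z\cap B(x,\ell)$ is finite, and
\[\sum_{a\in Z\cap B(x,\ell)}(1+|d(a)|)\le C,\qquad\int_{B(x,\ell)}|v|\le C\ell .\]
\end{proposition}

\section{Small values of $b$ and proof of Theorem \ref{thm:one}}\label{sec:small}

In this section $b>0$ and $\eps$ are both small, with no relation between them. As $(b,\eps)\to(0,0)$, we have $\ell\to\infty$ and $\eps\ell\to0$.

\subsection{Vortex cores}

We use the following theorem of Sandier, Shafrir and Mironescu \cite{Sa,Sh,Mi}. Suppose that $w:\R^2\to\C$ minimizes $\int|\nabla w|^2+\frac12(1-|w|^2)^2$ under compactly supported perturbations. Then $w$ is either a constant of modulus one or, up to a translation and a constant phase, a radial vortex $S(r)e^{\pm i\theta}$. The profile $S$ increases from $0$ to $1$, and $S'(0)>0$.

Define
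\[s=\min\Bigl\{\ell,\ \dist(Z,\partial D),\ \inf_{a\ne a'\in Z}|a-a'|\Bigr\}.\]

\begin{lemma}\label{lem:core}
There is $T\ge1$ such that, for small $b$ and $\eps$, the set $Z$ is finite, $\det\nabla u\ne0$ on $Z$, and
\[\rho\ge c\min\{1,\dist(\cdot,Z)\}\ \text{ in }D,\qquad \rho\ge\tfrac12\ \text{ where }\dist(\cdot,Z)\ge T.\]
Moreover, $s\to\infty$ as $(b,\eps)\to(0,0)$, uniformly among minimizers.
\end{lemma}

\begin{proof}
Take $(b_n,\eps_n)\to(0,0)$, minimizers $u_n$, and points $x_n$ in the closed domains. Use the gauge \eqref{eq:gauge}, with $R\to\infty$ so slowly that $A_n\to0$. A subsequence of $u_n(x_n+\cdot)$ converges in $C^1_{\rm loc}$, up to the boundary, on the plane or on a half-plane. The limit is minimal under compactly supported perturbations, which need not vanish on the boundary line.

In the half-plane case the even reflection of the limit is minimal in $\R^2$, because both halves of any perturbation are admissible. A radial vortex is not invariant under a reflection, so the limit is then a constant of modulus one.

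Nondegenerate zeros persist under $C^1$ convergence. Hence the limit is a vortex exactly when $x_n$ stays at bounded distance from the zeros of $u_n$. In that case the distance from $x_n$ to the boundary diverges. Also, in any large fixed disc around $x_n$, the function $u_n$ eventually has exactly one zero, and it is nondegenerate. All the assertions follow by contradiction, with $T$ chosen so that $S(T)>\frac12$.
\end{proof}

In particular $d(a)=\pm1$ and $|v|\le C/\min\{1,\dist(\cdot,Z)\}$. So \eqref{eq:curl} holds in $D$, and
\begin{equation}\label{eq:poisson}
-\Delta H=\nu-h-\curl f\quad\text{in }D,\qquad f:=v-j=(1-\rho^2)v .
\end{equation}

\subsection{A Jensen formula}

We first show that $f$ is negligible.

\begin{lemma}\label{lem:f}
Let $x\in\overline D$ and $t(x)=\min\{s,\dist(x,Z)\}$. If $t=t(x)\ge4T$, then
\begin{equation}\label{eq:cacc}
\int_{D\cap B(x,t/4)}\bigl(|\nabla H|^2+|f|\bigr)\le C\log^2t .
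\end{equation}
Moreover, for all $x\in\overline D$ and $a\in Z$,
\begin{equation}\label{eq:f}
\int_{D\cap B(x,s)}|f|\le C\log^3s,\qquad\int_{1<|y-a|<s/2}\frac{|f(y)|}{|y-a|}\,dy\le C .
\end{equation}
\end{lemma}

\begin{proof}
On $D\cap B(x,t/2)$ we have $\rho\ge\frac12$. Let $\chi$ be supported in $B(x,t/2)$ and equal to $1$ on $B(x,t/4)$, with $0\le\chi\le1$ and $|\nabla\chi|\le C/t$. Put $\kappa=H(x)$ if $B(x,t/2)\subset D$, and $\kappa=0$ otherwise. By \eqref{eq:dipole}, $|H-\kappa|\le C\log t$ on this disc. Test the first equation in \eqref{eq:polar} with $\chi^2(H-\kappa)$. Since $t^2|h|\le1$, we get
\[\int_D\chi^2|\nabla H|^2\le C\log^2t.\]
Testing the second equation with $\chi^2(1-\rho)$ gives
\[\int_D\chi^2\rho(1+\rho)(1-\rho)^2\le\int_D\chi^2|v|^2+\int_D|\nabla\chi|^2 .\]
As $|v|\le4|\nabla H|$ and $|f|\le(1-\rho)^2+|v|^2$ on the support of $\chi$, we obtain \eqref{eq:cacc}.

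The disc $B(x,2s)$ contains at most $C$ zeros. Hence the points $y\in D\cap B(x,s)$ with $t(y)\ge4T$ and $2^k\le t(y)<2^{k+1}$ are covered by $C$ discs of the type used in \eqref{eq:cacc}. They contribute at most $Ck^2$ to $\int|f|$. The points with $t(y)<4T$ contribute at most $C$, by the pointwise bound on $v$. Summing over $k$ gives the first bound in \eqref{eq:f}. For the second, note that $t(y)=|y-a|$ in $B(a,s/2)$ and that $\sum k^22^{-k}<\infty$.
\end{proof}

For $a\in Z$, let $M_a(r)$ be the mean of $H$ on $\partial B(a,r)$, and set
\[I_a(r)=\frac1{2\pi}\int_{B(a,r)}h(y)\log\frac r{|y-a|}\,dy,\qquad\text{so that }|I_a(r)|\le\frac{r^2}{4\ell^2}.\]

\begin{lemma}\label{lem:jensen}
Let $K\ge1$, $a\in Z$, $1\le r\le Ks$ and $B(a,r)\subset D$. Then
\begin{equation}\label{eq:jensen}
H(a)-M_a(r)=d(a)\log r+\sum_{a'\in Z\setminus\{a\}}d(a')\log_+\frac r{|a'-a|}-I_a(r)+\mathcal R,
\end{equation}
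where $|\mathcal R|\le C+C_Ks^{-1}\log^3s$ and $C$ does not depend on $K$.
\end{lemma}

\begin{proof}
Let $\tau$ be the counterclockwise unit tangent to the circles centered at $a$. For almost every $t$,
\[-2\pi tM_a'(t)=\int_{\partial B(a,t)}j\cdot\tau=\nu(B(a,t))-\int_{B(a,t)}h-\int_{\partial B(a,t)}f\cdot\tau .\]
Divide by $2\pi t$ and integrate over $(1,r)$. We have $|H(a)-M_a(1)|+|I_a(1)|\le C$. The term containing $f$ is estimated by the second bound in \eqref{eq:f} for $t<s/2$, and by the first one for $t\ge s/2$.
\end{proof}

In particular,
\begin{equation}\label{eq:near}
M_a(r)=H(a)-d(a)\log s+O(1)\qquad\text{for }s/4\le r\le s/2 .
\end{equation}

\subsection{Signs and separation}

Consider any sequence of minimizers with $(b,\eps)\to(0,0)$, and any sequence of zeros $a$. We omit the index. Put $\sigma=d(a)$ and
\[U(y)=1+\sigma\,\frac{H(a+sy)-H(a)}{\log s},\qquad y\in\R^2 .\]

\begin{lemma}\label{lem:sign}
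Along the sequence, $\dist(a,\partial D)/s\to\infty$ and $U\to0$ in $L^2_{\rm loc}(\R^2)$. For each fixed $K$, all the zeros in $B(a,Ks)$ eventually have degree $\sigma$.
\end{lemma}

\begin{proof}
By \eqref{eq:dipole}, $-o(1)\le U\le2+o(1)$ locally uniformly. Along a subsequence, $U$ converges locally weakly-$*$ to some $U_\infty\ge0$. Since $\eps s\to0$, we may also assume that $(D-a)/s$ converges to a set $P\supset B(0,1)$, which is the plane or a half-plane.

Test \eqref{eq:poisson} with $\psi((\cdot-a)/s)$, where $\psi\in C_c^\infty(P)$. The zeros are $s$-separated, $s^2|h|\le1$, and \eqref{eq:f} holds. Hence $\int U\Delta\psi=O(1/\log s)$, and $U_\infty$ is harmonic in $P$. By \eqref{eq:near}, its mean on $\{\frac14<|y|<\frac12\}$ is zero. Therefore $U_\infty=0$ in $P$.

Suppose that $P$ is a half-plane. Then \eqref{eq:mono} gives $|H(a)|\le\frac12\log s+O(1)$. Since $H=0$ outside $D$, we get $U_\infty\ge\frac12$ outside $P$. On the other hand, $t(x)=s$ for $x\in\partial D$. So \eqref{eq:cacc} shows that $U$ is bounded in $H^1$ near a point of $\partial P$. An $H^1$ function cannot jump across a line, which is a contradiction.

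Thus $P=\R^2$. Since $U\ge-o(1)$ and $U$ is locally bounded, its weak convergence to $0$ is strong in $L^2_{\rm loc}$.

Finally, suppose that $a'=a+sy'$ is a zero of degree $-\sigma$ with $|y'|\le K$. By \eqref{eq:near} at $a'$, the mean of $U$ on $\{\frac14<|y-y'|<\frac12\}$ is $U(y')+1+o(1)\ge1-o(1)$. This contradicts $U\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
In view of Lemma \ref{lem:core}, it suffices to prove two claims for any sequence as above: $\liminf s/\ell>0$, and eventually $\sigma=+1$.

Fix $K\ge1$ and use \eqref{eq:jensen} with $r=Ks$, which Lemma \ref{lem:sign} allows. Multiply it by $\sigma$ and compare with \eqref{eq:dipole}. The terms $\log r$ cancel, and eventually
\begin{equation}\label{eq:key}
\sum_{a'\in Z\setminus\{a\}}\log_+\frac{Ks}{|a'-a|}-\sigma I_a(Ks)\le C_1,
\end{equation}
with $C_1$ independent of $K$.

Suppose that $s/\ell\to0$ along a subsequence. By Lemma \ref{lem:sign}, the minimum defining $s$ is then attained by a pair of zeros $a,a'$. Since $I_a(Ks)\to0$, \eqref{eq:key} gives $\log K\le C_1$. This is false for large $K$, and the first claim follows.

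Suppose now that $\sigma=-1$ along a subsequence. If $\hex\ge\lge$, then \eqref{eq:mono} gives $h\ge(\frac14-o(1))\ell^{-2}$ everywhere. If $\hex<\lge$, then $\eps^2\lge\le\ell^{-2}\le2\eps^2\lge$, and $\log s=(1+o(1))\lge$ by the first claim. Using \eqref{eq:mono} at $a$, we get in this case
\[h(a+sy)\ge\eps^2\bigl(H(a)+(1-U(y))\log s\bigr)\ge\bigl(\tfrac14-o(1)-C|U(y)|\bigr)\ell^{-2}.\]
Since $U\to0$ in $L^2_{\rm loc}$, both cases give $I_a(Ks)\ge(\frac1{16}-o(1))K^2s^2/\ell^2$. For large $K$, this contradicts \eqref{eq:key} and the first claim.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local} for $b\le b_0$}

We now know that $s\ge c\ell$ and that all degrees equal $1$. This gives the bound on the number of zeros.

Let $a\in Z$, $1\le r\le K\ell$ and $B(a,r)\subset D$. By \eqref{eq:dipole}, the function $H-H(a)+\log r$ is at least $-C$ on $B(a,r)$. By \eqref{eq:jensen}, its mean on this disc is at most $C_K$. Hence
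\begin{equation}\label{eq:L1}
\frac1{r^2}\int_{B(a,r)}|H-H(a)+\log r|\le C_K .
\end{equation}

\emph{Step 1: every $x\in D_6$ is within distance $C\ell$ of a zero.} Let $\widetilde H$ be the convolution of $H$ with a standard mollifier supported in $B(0,\ell)$. If $B(y,\ell)\subset D\setminus Z$, then \eqref{eq:poisson} and \eqref{eq:f} give
\[\Delta\widetilde H(y)\ge\tfrac12\ell^{-2}-C\ell^{-3}\log^3\ell\ge\tfrac14\ell^{-2},\]
after decreasing $b_0$ and $\eps_0$. From now on $b_0$ is fixed.

Let $y$ be a maximum point of $\widetilde H-|\cdot-x|^2/(20\ell^2)$ on $\R^2$. By \eqref{eq:mono}, $|y-x|\le5\lambda$, so $B(y,3\ell)\subset D$. Since $\Delta\widetilde H(y)\le\frac15\ell^{-2}$, the disc $B(y,\ell)$ contains a zero $a$. By \eqref{eq:L1} with $r=2\ell$, and by \eqref{eq:dipole},
\[\widetilde H(y)\le H(a)-\log\ell+C,\qquad\widetilde H(x)\ge H(a)-\log(3\ell+|x-y|)-C .\]
Therefore
\[\frac{|x-y|^2}{20\ell^2}\le\widetilde H(y)-\widetilde H(x)\le\log\Bigl(3+\frac{|x-y|}{\ell}\Bigr)+C,\]
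and so $|x-y|\le C\ell$.

\emph{Step 2: the integral of $|v|$.} Let $x\in D_7$ and $y\in B(x,\ell)$. Let $a$ be a zero closest to $y$, and put $t=|y-a|$. By Step 1, $t\le C\ell$. If $t\ge4T$, the first equation in \eqref{eq:polar} is uniformly elliptic in $B(y,t/2)$. Local boundedness \cite[Thm.~4.1]{HL}, Caccioppoli's inequality and \eqref{eq:L1} with $r=2t$ give
\[\|\nabla H\|_{L^2(B(y,t/4))}\le\frac C{t^2}\int_{B(y,t/2)}|H-H(a)+\log 2t|+Ct^2\|h\|_\infty\le C.\]
Thus $\int_{B(y,t/4)}|v|\le Ct$. As in Lemma \ref{lem:f}, at most $C$ such discs are needed for each dyadic value of $t$, and the points with $t<4T$ contribute at most $C$. Summation gives $\int_{B(x,\ell)}|v|\le C\ell$. \qed

\section{Zeros up to the second critical field}\label{sec:large}

In this section $b_0\le b\le\beta$, so that $\ell$ is comparable to $1$. We write $A_0(x)=\frac12(-x_2,x_1)$.

\subsection{Entire solutions}

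We need analyticity with uniform bounds. This is classical \cite{Mo}, and we include a short proof.

\begin{lemma}\label{lem:analytic}
Let $V:B(0,4)\to\R^k$ solve $\Delta V=P(x,V,\nabla V)$, where $P$ is a polynomial of degree at most $3$. Suppose that the coefficients of $P$ and $\|V\|_{C^1}$ are bounded by $M$. Then $V$ has a holomorphic extension to a neighborhood of $\overline{B(0,3)}$ in $\C^2$. The neighborhood and a bound for the extension depend only on $k$ and $M$.
\end{lemma}

\begin{proof}
For $|x_0|\le3$ and small $r$, the function $Y(x)=(V(x_0+rx)-V(x_0))/r$ is bounded in $C^4(\overline{B(0,1)})$, by Schauder estimates. It solves
\[Y=Y_0+r\Delta^{-1}P\bigl(x_0+rx,V(x_0)+rY,\nabla Y\bigr).\]
Here $Y_0$ is the harmonic function with the boundary values of $Y$, and $\Delta^{-1}$ is the Dirichlet inverse on the unit disc.

Let $\mathcal W$ be the Banach algebra of series $\sum c_{pq}z^p\bar z^q$ with norm $\sum|c_{pq}|$. Let $\mathcal W^1$ consist of the elements whose first derivatives lie in $\mathcal W$. Then $Y_0$ is bounded in $\mathcal W^1$. Moreover, $\Delta^{-1}:\mathcal W\to\mathcal W^1$ is bounded, because
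\[\Delta^{-1}(z^p\bar z^q)=\frac{z^{p+1}\bar z^{q+1}-z^{p-q}}{4(p+1)(q+1)}\qquad(p\ge q),\]
and similarly for $p<q$. For $r$ small in terms of $k$ and $M$, the right side of the equation is a contraction on a fixed large ball of $\mathcal W^1$. It is also a contraction on a larger ball of $C^1$ that contains $Y$. The two fixed points coincide, so $Y$ is bounded in $\mathcal W^1$. Treating $z$ and $\bar z$ as independent variables gives the extension.
\end{proof}

We also use the following bound of Fournais and Helffer \cite[Sect.~3]{FH2}. There is a universal $C_{\max}$ such that, for $\gamma>1$, every bounded solution of $-\nabla_{A_0}^2w=\gamma(1-|w|^2)w$ in $\R^2$ satisfies $|w|\le C_{\max}\sqrt{\gamma-1}$.

Let $\cK$ be the set of pairs $(b,U)\in[b_0,1]\times C^2(\R^2;\C)$ such that $|U|\le C_{\max}b_0^{-1/2}$,
\begin{equation}\label{eq:K}
-\nabla_{bA_0}^2U=\bigl(1-(1-b)|U|^2\bigr)U,\qquad\int_{\R^2}(2|U|^2-1)e^{-b|x|^2/2}\,dx\ge0,
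\end{equation}
and, for every compactly supported $\phi\in H^1(\R^2;\C)$,
\begin{equation}\label{eq:Q}
\mathcal Q(\phi):=\int_{\R^2}\Bigl(|\nabla_{bA_0}\phi|^2-\bigl(1-(1-b)|U|^2\bigr)|\phi|^2+2(1-b)(\Real\bar U\phi)^2\Bigr)\ge0 .
\end{equation}
By elliptic estimates, $\cK$ is compact in $[b_0,1]\times C^1_{\rm loc}$. Each such $U$ is real analytic, and $U\not\equiv0$ by \eqref{eq:K}.

We now return to minimizers. Given $x_0\in D_6$, translate $x_0$ to the origin. In the largest disc around it contained in $D$, use the gauge $A=bA_0+\nabla^\perp\xi$, where $\Delta\xi=h-b$ and $\xi$ vanishes on the boundary of the disc. By \eqref{eq:h}, $|\nabla\xi|\le C\eps\lge$. Let $W_{x_0}$ denote $u/\sqrt{1-b}$ in this gauge.

The equation in \eqref{eq:gauge} and $\Delta A=-\eps^2j$ form a system for $(u,A)$ to which Lemma \ref{lem:analytic} applies. The lemma also applies to \eqref{eq:K}. We can therefore fix a convex neighborhood $N\subset\C^2$ of $\overline{B(0,3)}$ such that $u$ and the elements of $\cK$ extend, with uniform bounds, to a larger one. We write $\|W\|_N$ for the supremum on $N$ of $|W_1|+|W_2|$, where $W_1$ and $W_2$ are the holomorphic extensions of $\Real W$ and $\Imag W$. By Montel's theorem, $\cK$ is compact for $\|\cdot\|_N$ too.

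\begin{lemma}\label{lem:approx}
For every $\beta<1$ and $\tau>0$ there is $\eps_0>0$ with the following property. If $\eps<\eps_0$, $b\in[b_0,\beta]$ and $x_0\in D_6$, then $|b-b'|+\|W_{x_0}-U\|_N<\tau$ for some $(b',U)\in\cK$.
\end{lemma}

\begin{proof}
Take any sequence with $\eps\to0$. Along a subsequence $b\to b'\le\beta$, and $u$ converges in $C^1_{\rm loc}(\R^2)$ and for $\|\cdot\|_N$. The limit $w$ is a bounded solution of $-\nabla_{b'A_0}^2w=(1-|w|^2)w$. Put $U=w/\sqrt{1-b'}$.

The bound on $|U|$ is that of \cite{FH2} with $\gamma=1/b'$. The nonnegativity of the second variation of $E$ passes to the limit and gives \eqref{eq:Q}. Finally, let $\phi=e^{-b'|x|^2/4}$, which is admissible by approximation. Since $\int|\nabla_{b'A_0}\phi|^2=b'\int\phi^2$, we have
\[0\le\mathcal Q(\phi)+\mathcal Q(i\phi)=2(1-b')\int(2|U|^2-1)\phi^2 .\]
Thus $(b',U)\in\cK$.
\end{proof}

\subsection{Stability excludes nodal lines}

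\begin{lemma}\label{lem:isolated}
Let $(b,U)\in\cK$. Every zero of $U$ is isolated. Moreover, it is isolated among the common zeros in $\C^2$ of the holomorphic extensions of $\Real U$ and $\Imag U$.
\end{lemma}

\begin{proof}
\emph{Local structure.} Use coordinates centered at a zero. By \eqref{eq:K}, the first nonzero Taylor term of $U$ is a homogeneous harmonic polynomial, of some degree $k\ge1$. After multiplying $U$ by a constant phase, its real part $p$ is nonzero. So $p$ is a product of $k$ real linear forms, no two of which are proportional.

Rotate the axes so that $p(0,1)\ne0$. Apply the implicit function theorem to $x_1^{-k}(\Real U)(x_1,x_1\zeta)$ at the $k$ simple real roots of $p(1,\zeta)$. We obtain $k$ real analytic arcs through the origin, with distinct tangents, on which $\Real U=0$. By Weierstrass preparation, their complexifications contain all the nearby complex zeros of $\Real U$.

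On each arc, $\Imag U$ is an analytic function of one variable. It either vanishes identically, or has an isolated complex zero at the origin. Hence the second assertion follows from the first. It also follows that the set $\Gamma$ of non-isolated zeros is closed, and that near each of its points it is a finite union of arcs passing through that point.

\emph{The set $\Gamma$ is empty.} Otherwise $\Gamma$ is a nonempty locally finite graph without endpoints. Following its edges in both directions, we find either a simple closed curve or a simple curve going to infinity at both ends. By Jordan's theorem, the complement of this curve has two components. Let $\omega$ be one of them. The function $\phi=iU\mathbf 1_\omega$ is locally Lipschitz.

For real $\chi\in C_c^\infty(\R^2)$, testing \eqref{eq:K} with $\chi^2U\mathbf 1_\omega$ gives
\[\mathcal Q(\chi\phi)=\int_\omega|U|^2|\nabla\chi|^2 .\]
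Choose logarithmic cutoffs $\chi_R$, equal to $1$ on $B(0,R)$, with $\int|\nabla\chi_R|^2\to0$ as $R\to\infty$. For $\psi\in C_c^\infty(\R^2;\C)$ and large $R$, the bilinear form associated with $\mathcal Q\ge0$ satisfies
\[|\mathcal Q(\phi,\psi)|^2=|\mathcal Q(\chi_R\phi,\psi)|^2\le\mathcal Q(\chi_R\phi)\,\mathcal Q(\psi)\longrightarrow0 .\]
So $\phi$ is a weak solution of the linearized equation. This is an elliptic system with analytic coefficients, and hence $\phi$ is analytic. It vanishes on the other component, and therefore everywhere. Then $U=0$ on $\omega$, so $U\equiv0$, which is a contradiction.
\end{proof}

\subsection{Uniform bounds}

\begin{lemma}\label{lem:uniform}
There is an integer $C_2$ such that, for every $\eta>0$, there are $\tau,m>0$ with the following property. If $\|W-U\|_N<\tau$ for some $(b,U)\in\cK$, then:
\begin{enumerate}[\rm i)]
\item $W$ has finitely many zeros in $\overline{B(0,2)}$, all isolated, and
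\[\sum_{|a|\le2,\ W(a)=0}(1+|d(a)|)+\int_{B(0,2)}\Bigl|\Imag\frac{\nabla W}W\Bigr|\le C_2;\]
\item the set $\{|W|\le m\}\cap\overline{B(0,2)}$ is covered by at most $C_2$ open discs of radius $\eta$ with centers in $\overline{B(0,2)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) By compactness of $\cK$, it suffices to show that these quantities stay bounded along any sequence with $\|W_n-U\|_N\to0$, where $(b,U)\in\cK$. This is clear away from the zeros of $U$, of which there are finitely many in $\overline{B(0,2)}$. Consider one of them and move it to the origin.

By Lemma \ref{lem:isolated}, the extension of $(\Real U,\Imag U)$ is a holomorphic map into $\C^2$ with an isolated zero, of some finite multiplicity $\mu$. This multiplicity is stable under perturbations \cite[Ch.~5]{GH}. So, for large $n$, the extension of $(\Real W_n,\Imag W_n)$ has at most $\mu$ zeros in a fixed small ball of $\C^2$. This bounds the number of real zeros.

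Next, $U(\cdot,0)\not\equiv0$. Choose small $r,r'>0$ such that $U(\zeta,x_2)\ne0$ for complex $|\zeta|=r$ and real $|x_2|\le r'$. For large $n$, the holomorphic function $W_n(\cdot,x_2)$ has a fixed number $k$ of zeros $\zeta_1,\dots,\zeta_k$ in $\{|\zeta|<r\}$. Cauchy's formula gives
\[\frac{\partial_1W_n}{W_n}(x_1,x_2)=\sum_{q=1}^k\frac1{x_1-\zeta_q}+O(1),\qquad|x_1|\le r/2,\]
uniformly in $n$ and $x_2$. For every $\zeta\in\C$ we have $\int_\R|\Imag(x_1-\zeta)^{-1}|\,dx_1\le\pi$. Hence the variation of the phase of $W_n$ is uniformly bounded on the horizontal segments near the origin. The same holds for vertical segments. Fubini's theorem now bounds the integral, and integration along small squares bounds each degree.

ii) Otherwise there would be a sequence $W_n\to U$, with $(b,U)\in\cK$, for which the covering fails with $m=1/n$. By i), $U$ has at most $C_2$ zeros in $\overline{B(0,2)}$. For large $n$, the discs of radius $\eta$ around these zeros give the required covering.
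\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local} for $b\ge b_0$]
Cover $B(x,\ell)$ by at most $C$ discs $B(x_0,2)$ with $x_0\in D_6$. In each of them $v=\Imag(\nabla W_{x_0}/W_{x_0})-A$ and $|A|\le C$. Now apply Lemmas \ref{lem:approx} and \ref{lem:uniform}.
\end{proof}

\section{Vortex balls and proofs of Theorems \ref{thm:balls} and \ref{thm:zeros}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:zeros}}

Finiteness and item i) follow from Proposition \ref{prop:local}, which also shows that \eqref{eq:curl} holds in $D_7$.

Let $\nu_*$ be the restriction of $\nu$ to $D_{10}$. After scaling, the upper bound in ii) reads
\begin{equation}\label{eq:goal}
\Bigl|\int\phi\,d\nu_*-b\int_D\phi\Bigr|\le C\sqrt b\,\eps^{-2}
\end{equation}
for every $1$-Lipschitz function $\phi$ with compact support in $D$.

Let $0\le\chi\le1$ vanish outside $D_{11}$ and equal $1$ on $D_{12}$, with $|\nabla\chi|\le1/\lambda$. Outside $D_{12}$ we have $|\phi|\le12\lambda$, so $\chi\phi$ is $13$-Lipschitz. By \eqref{eq:curl} and Proposition \ref{prop:local},
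\[\Bigl|\int\chi\phi\,d\nu_*-\int\chi\phi\,h\Bigr|\le13\int_{D_{11}}|v|\le C\eps^{-2}\ell^{-1}.\]
By \eqref{eq:h} and $|\phi|\le C/\eps$, replacing $h$ by $b$ costs at most $C\eps^{-1}\lge$. The layer $D\setminus D_{12}$ has area at most $C\lambda/\eps$, and $|\nu_*|(D\setminus D_{12})\le Cb\lambda/\eps$. So $(1-\chi)\phi$ contributes at most $Cb\lambda^2/\eps=C\eps^{-1}\lge$. Since $\lge\le\sqrt b/\eps$ by \eqref{eq:range}, we obtain \eqref{eq:goal}.

For the lower bound, note that $Z_*$ has at most $C\hex$ points. If $c>0$ is small, the points within distance $2c\hex^{-1/2}$ of $Z_*\cup\partial\Omega$ fill at most half of $\Omega$. Consider the test function
\[\varphi=\bigl(\dist(\cdot,Z_*\cup\partial\Omega)-c\hex^{-1/2}\bigr)_+ .\]
It vanishes on $Z_*$, and its integral over $\Omega$ is at least $\frac c2|\Omega|\hex^{-1/2}$. This completes ii).

For iii), let $Q\subset D_{10}$ be convex, of diameter $r$ in the scaled variables. Test \eqref{eq:curl} with $\phi=(1-\dist(\cdot,Q)/\ell)_+$. The $\ell$-neighborhood of $\partial Q$ is covered by $C(1+r/\ell)$ discs of radius $\ell$. Hence Proposition \ref{prop:local} and \eqref{eq:h} give
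\[\bigl|\nu(Q)-b|Q|\bigr|\le C(1+r/\ell)+\eps^2\lge\,r^2 .\]
Since $r\le C/\eps$, the last term is at most $C\sqrt b\,r$. Scaling back gives iii). \qed

\subsection{Proof of Theorem \ref{thm:balls}}

Each ball constructed below contains a zero, and there are at most $C\hex$ balls. The lower bound in ii) therefore follows from the test function just used, with $Z_*$ replaced by the set of centers.

If $b\le b_0$, take the discs of Theorem \ref{thm:one} iii). The zeros are $c\ell$-separated in the whole of $D$, so the proof of \eqref{eq:goal} applies with $\nu$ in place of $\nu_*$. From now on let $b\ge b_0$.

\emph{Step 1: covering the zeros.} Apply Lemma \ref{lem:uniform} ii) to $W_{x_0}$ for all $x_0\in\Z^2\cap D_8$. This covers the set $\{x\in D_9:\rho\le m\sqrt{1-b}\}$ by open discs of radius $\eta$. Any closed unit disc contains at most $C_3$ of their centers, where $C_3$ does not depend on $\eta$. Fix $\eta=1/(2C_3)$, which also fixes $m$.

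Whenever two discs have intersecting closures, replace them by a disc that contains both and whose radius is the sum of the two radii (this is the usual merging step, see \cite{SS3}). By induction, each disc is formed from at most $C_3$ original ones. Indeed, merging two such discs gives a radius of at most $2C_3\eta=1$, so the new disc contains at most $C_3$ original centers.

We end with discs that have disjoint closures and radii at most $\frac12$. Keep those that contain a zero in $D_{10}$, and call them $B(a_i,\varrho_i)$. They lie in $D_9$ and have level $m\sqrt{1-b}$. By Lemma \ref{lem:uniform} i), their degrees satisfy $|d_i|\le C_2$.

Moving each zero to the center of its disc changes $\int\phi\,d\nu_*$ by at most $C\eps^{-2}$. The zeros of these discs that lie outside $D_{10}$ contribute at most $C\lambda^2/\eps\le C\eps^{-2}$. Thus \eqref{eq:goal} holds for the measure $2\pi\sum d_i\delta_{a_i}$. It remains to obtain positive degrees.

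\emph{Step 2: $b$ close to $1$.} If $(1,U)\in\cK$, then $U=F(z)e^{-|z|^2/4}$ with $F$ entire. To see this, let $\Pi=2\partial_{\bar z}+z/2$. Then $\Pi^*\Pi=-\nabla_{A_0}^2-1$ and $\Pi\Pi^*=-\nabla_{A_0}^2+1$. The function $V=\Pi U$ is bounded, by elliptic estimates, and solves $\nabla_{A_0}^2V=V$. Hence $\Delta|V|^2\ge2|V|^2$, which forces $V=0$.

By compactness of $\cK$ and Lemma \ref{lem:approx}, there is $b_1\in(b_0,1)$ with the following property. If $b\in[b_1,\beta]$ and $\eps$ is small, each $W_{a_i}$ satisfies $\|W_{a_i}-U\|_N<m/4$ for some $(1,U)\in\cK$. On $\{|z|=\varrho_i\}$ we then have $|U|\ge3m/4$. So $d_i$ is the number of zeros of $F$ in $B(0,\varrho_i)$, counted with multiplicity.

If $d_i=0$, the minimum principle for $F$ gives $|U|\ge\frac34e^{-1/16}m>m/4$ in this disc. Then $W_{a_i}$ has no zero there, contrary to the choice of the discs. Hence $d_i\ge1$, and the theorem is proved for $b\ge b_1$.

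\emph{Step 3: $b_0<b<b_1$.} We select a subfamily of the balls of positive degree. Tile the plane with half-open squares of side $r$, and call a square $Q$ interior if $Q\subset D_{11}$. For an interior square, put $n_Q=\sum_{a_i\in Q}d_i$. By Theorem \ref{thm:zeros} i) and iii),
\[n_Q\ge\frac{b_0r^2}{2\pi}-C(1+r).\]
Fix $r$ so large that $n_Q\ge C_2$.

Go through each row of squares from left to right, carrying a surplus $e\in[0,C_2)$ that starts at $0$. In an interior square $Q$, select balls of positive degree centered in $Q$, one at a time, until their total degree $n'_Q$ is at least $n_Q-e$. This is possible, because these balls have total degree at least $n_Q$. The new surplus $e+n'_Q-n_Q$ again lies in $[0,C_2)$. In the other squares select nothing, and set $n_Q=n'_Q=0$.

The partial sums of $n'_Q-n_Q$ along each row are thus bounded by $C_2$. Let $q_Q$ be the center of $Q$, and extend $\phi$ by zero. Summation by parts along the rows gives
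\[\Bigl|\sum_Q(n'_Q-n_Q)\phi(q_Q)\Bigr|\le C\eps^{-2}.\]
Replacing $\phi(a_i)$ by $\phi(q_Q)$ for $a_i\in Q$ costs at most $C\eps^{-2}$. The balls centered in non-interior squares contribute at most $C\lambda^2/\eps\le C\eps^{-2}$. Hence the selected family satisfies \eqref{eq:goal}, which completes the proof. \qed

\end{document}
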